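# The pentagon equation defines the profinite Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of Drinfeld's pentagon equation in the free profinite group of rank two comes from an element of $\widehat{GT}$. The hexagon equations and the invertibility condition are automatic, which answers a question of Furusho. The pentagon also implies the additional relations of Nakamura and Schneps, so their action on the Teichmüller tower in all genera is an action of the whole of $\widehat{GT}$. In the opposite direction, we determine the finite-level images of the group $\widehat{GT}_0$ defined without the pentagon, and show that $\widehat{GT}$ has uncountable index in it. Finally, we exhibit a fake charming GT-shadow.

## 1. Introduction

Subgroups of profinite groups are closed and homomorphisms are continuous. We write $u^g=g^{-1}ug$ and $\operatorname{Ad}(g)u=gug^{-1}$. Let $F$ be the free profinite group on $x,y$, let $F'$ be its commutator subgroup, and put $z=(xy)^{-1}$. Let $\sigma_i$ be the Artin generators of the braid group $B_n$. The pure braid group $PB_n$ is generated by the elements
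$$x_{ij}=\sigma_{j-1}\cdots\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1}.$$

Drinfeld's group $\widehat{GT}$ [Dr] consists of the pairs $(\lambda,f)\in\widehat{\mathbb Z}^\times\times F'$, with $\lambda=2m+1$, that satisfy the hexagon equations
$$f(x,y)f(y,x)=1,\tag{I}$$
$$f(z,x)\,z^m f(y,z)\,y^m f(x,y)\,x^m=1,\tag{II}$$
the pentagon equation in $\widehat{PB}_4$,
$$f(x_{23},x_{34})\,f(x_{12}x_{13},x_{24}x_{34})\,f(x_{12},x_{23})=f(x_{12},x_{23}x_{24})\,f(x_{13}x_{23},x_{34}),\tag{III}$$
and the invertibility condition that $x\mapsto x^\lambda$, $y\mapsto (y^\lambda)^f$ is an automorphism of $F$. The pair is determined by this automorphism, and the group law is composition. Omitting (III) gives the coarse, or gentle, group $\widehat{GT}_0$ [HS, DG].

For $(\lambda,f)\in\widehat{GT}$ there is a unique $g\in F$ with $f(x,y)=g(y,x)^{-1}g(x,y)$ [LS]. The Kummer cocycle $\rho_2\in\widehat{\mathbb Z}$ is given by $g\equiv(xy)^{\rho_2}\bmod F'$. The Nakamura–Schneps subgroup $\widehat{NS}\subset\widehat{GT}$ [NS] is defined by two more relations:
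$$f(\sigma_1\sigma_3,\sigma_2^2)=g(x_{45},x_{51})\,f(x_{12},x_{23})\,f(x_{34},x_{45}),\tag{III$'$}$$
$$f(\sigma_1,\sigma_2^4)=\sigma_2^{8\rho_2}\,f(\sigma_1^2,\sigma_2^2)\,\sigma_1^{4\rho_2}\,(\sigma_1\sigma_2)^{-6\rho_2}.\tag{IV}$$
The first is read in the profinite mapping class group of the sphere with five unordered points, where $x_{45}=(\sigma_1\sigma_2)^3$ and $x_{51}=(\sigma_2\sigma_3)^3$. The second is read in $\widehat B_3$. One has
$$G_{\mathbb Q}\subset\widehat{NS}\subset\widehat{GT}\subset\widehat{GT}_0 .$$

### Previous results

Furusho [Fu] proved that the pentagon implies the hexagons in the pro-unipotent, pro-$\ell$ and pro-nilpotent settings, with $\lambda$ possibly in a quadratic extension. He asked for a profinite version [Fu, Question 14]. Dolgushev, Le and Lorenz [DLL, §4.3] tested the implication in 35 finite quotients and found that it fails in most of them.

Hatcher–Lochak–Schneps [HLS] and Nakamura–Schneps [NS] realized Grothendieck's "Teichmüller lego" in all genera by imposing extra relations. In 2026, Lochak, Nakamura and Schneps [LNS] proved that all of $\widehat{GT}$ acts on the profinite mapping class groups with at most one marked point. They record as open whether the extra relations define a proper subgroup. A preprint of Boggi [Bo] asserts, by different methods, an outer action of $\widehat{GT}$ on a version of the tower; we do not use it. Enriquez [En] showed that a different family of relations, due to Ihara, holds on all of $\widehat{GT}$.

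Finite approximations to $\widehat{GT}_0$ are studied in [Gu, DG, BDHP]. To my knowledge, neither $\widehat{GT}\neq\widehat{GT}_0$ nor $G_{\mathbb Q}\ne\widehat{GT}_0$ was known. Pro-unipotent computations do not decide this, because it was not known how to lift a nilpotent solution to a profinite one.

### New results

**Theorem A.** *Let $f\in F$ satisfy* (III). *Then there is $\lambda\in\widehat{\mathbb Z}^\times$, unique up to sign, such that $(\lambda,f)\in\widehat{GT}$.*

Furusho's question assumes that a certain element $24c_2(f)+1$ has a square root $\lambda$ in $\widehat{\mathbb Z}$. Theorem A shows that such a root always exists, and that exactly two of the square roots satisfy (II).

**Theorem B.** *Every element of $\widehat{GT}$ satisfies* (III′) *and* (IV). *That is, $\widehat{NS}=\widehat{GT}$.*

Consequently [NS, Theorems 1.3 and 1.4] apply to the full group. For every surface with a quilted pants decomposition, $\widehat{GT}$ acts on the profinite mapping class group. Changing the decomposition changes the action by explicit inner automorphisms, and the actions are compatible with inclusions of subsurfaces carrying the induced decomposition. Likewise, the faithful action of $\widehat{NS}$ on the profinite modular operad of surfaces [BR] is an action of $\widehat{GT}$.

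**Theorem C.** *The index of $\widehat{GT}$ in $\widehat{GT}_0$ is $2^{\aleph_0}$. In particular, the pentagon does not follow from the other conditions, and $G_{\mathbb Q}\to\widehat{GT}_0$ is not surjective.*

Theorem C comes from a lifting theorem that also gives an exact finite criterion for membership in the finite-level images of $\widehat{GT}_0$ (Theorem 5.3). Section 6 answers the question of [DLL] on fake charming shadows. We do not decide whether $G_{\mathbb Q}=\widehat{GT}$.

## 2. Preliminaries

### The pentagon

Let $f\in F$ satisfy (III). If $f\equiv x^iy^j\bmod F'$, abelianizing (III) gives $x_{12}^ix_{34}^j=1$. Thus $f\in F'$. It follows that $f(u,v)=1$ when $u$ and $v$ commute, and that
$$f(uk,vl)=f(u,v)\quad\text{if $k,l$ commute with each other and with $u,v$.}\tag{2.1}$$

Work in $\widehat{PB}_4$ modulo the central subgroup generated by the full twist $x_{12}x_{13}x_{23}x_{14}x_{24}x_{34}$. Put
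$$X=x_{12},\quad Y=x_{23},\quad a=x_{14},\quad b=x_{24},\quad c=x_{34},$$
$$d=(abc)^{-1}=x_{12}x_{13}x_{23},\qquad t=ab,\qquad s=bc .$$
By Artin's presentation, this quotient is $\Pi\rtimes\langle X,Y\rangle$. Here $\langle X,Y\rangle$ is free profinite of rank two, $\Pi=\langle a,b,c,d\mid abcd=1\rangle$ is free profinite of rank three, and
$$\operatorname{Ad}X:(a,b,c,d)\mapsto(a^t,b^t,c,d),\qquad \operatorname{Ad}Y:(a,b,c,d)\mapsto(a,b^s,c^s,d).\tag{2.2}$$
In particular, $Y$ commutes with $s$, and $Ys$ commutes with $b$ and $c$. Equation (III) gives
$$f(Y,c)f(dY^{-1},s)f(X,Y)=f(X,Ysc^{-1})f(X^{-1}d,c).$$
By (2.1), we may write this in either of the forms
$$f(Y,c)\,f(d,Ys)\,f(X,Y)=f(X,Ys)\,f(d,c),\tag{2.3}$$
$$f(s^{-1},c)\,f(d,s)\,f(X,Y)=f(X,Ys)\,f(d,c).\tag{2.4}$$

**Lemma 2.1.** *Let $y_1,\dots,y_5$ be elements of a profinite group. Suppose that $y_i$ commutes with $y_{i+2}$ for all $i$ mod $5$, and that $y_1y_4^{-1}y_3^{-1}$ commutes with $y_5y_2^{-1}y_3^{-1}$. Then*
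$$f(y_2,y_3)\,f(y_4,y_5)\,f(y_1,y_2)=f(y_1,y_5)\,f(y_4,y_3).\tag{2.5}$$

*Proof.* Send $(X,Y,c,d,Ys)$ to $(y_1,\dots,y_5)$. Define the images of $b$ and $a$ by $b=sc^{-1}$ and $a=(sd)^{-1}$. We check (2.2) for the images.

The element $X$ commutes with $c$, $d$ and $t=(cd)^{-1}$. By the last hypothesis, $Xt$ commutes with $b$, hence also with $a=tb^{-1}$. The element $Y$ commutes with $d$ and $s$, hence with $a$. Finally, $Ys$ commutes with $c$ and $s$, hence with $b$. So we have a homomorphism, and it maps (2.3) to (2.5). ∎

Taking $(y_1,\dots,y_5)=(x,y,x,1,1)$ recovers the known fact that (III) implies (I).

### The hexagons

Let $\Gamma$ be the profinite completion of $B_3/Z(B_3)=PSL_2(\mathbb Z)$. It is the free profinite product of the groups generated by $\theta=\sigma_1\sigma_2\sigma_1$ and $\beta=\sigma_1\sigma_2$, of orders $2$ and $3$. Identify $F$ with the kernel of $\Gamma\to S_3$ by $x=\sigma_1^2$ and $y=\sigma_2^2$. Then $\operatorname{Ad}\theta$ exchanges $\sigma_1$ and $\sigma_2$, and $\operatorname{Ad}\beta$ sends $x\mapsto y\mapsto z\mapsto x$.

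Equation (I) says that $(f^{-1}\theta)^2=1$. Equation (II) says that $\beta^{-1}y^mf=(f^{-1}\theta\sigma_1^{-\lambda})^{-1}$ has trivial cube. This gives the standard identification of $\widehat{GT}_0$ with the group of automorphisms $\alpha$ of $\Gamma$ of the form
$$\alpha(\sigma_1)=\sigma_1^\lambda,\qquad \alpha(\theta)=f^{-1}\theta,\qquad (\lambda,f)\in\widehat{\mathbb Z}^\times\times F'.\tag{2.6}$$
Such an automorphism sends $\sigma_2$ to $(\sigma_2^\lambda)^f$.

## 3. Proof of Theorem A

Let $f$ satisfy (III). The argument takes place in the profinite Bass–Serre tree of the splitting of $\Pi$ along $s$. The pentagon produces two subtrees invariant under a common element. We show that they share two adjacent edges, and this yields the hexagon. We prove the facts about trees that we need.

### 3.1. An element in two subgroups

Put $A_1=\langle b,c\rangle$, $A_2=\langle d,a\rangle$ and $S=\langle s\rangle$. Note that $da=s^{-1}$. By (2.4),
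$$f(d,s)f(X,Y)=f(s^{-1},c)^{-1}f(X,Ys)f(d,c).$$
Let $\varphi\in\operatorname{Aut}\Pi$ be $\operatorname{Ad}$ of this element. It acts trivially on $\Pi^{\rm ab}$. Since $f(X,Y)$ commutes with $d$, and $f(X,Ys)$ commutes with $c$, we have
$$u:=\varphi\big(c^{f(d,c)}\big)=c^{f(s^{-1},c)}\in A_1,\qquad v:=\varphi(d)=d^{f(s,d)}\in A_2.\tag{3.1}$$
Let $V=\varphi\langle c,d\rangle$. It is free on $\varphi(c)$ and $v$, and $u$ is conjugate in $V$ to $\varphi(c)$. It contains $\tau:=\varphi(t)$.

Let $\iota$ be the involution of $\Pi$ exchanging $a\leftrightarrow c$ and $b\leftrightarrow d$. It inverts $s$ and $t$, and exchanges $A_1$ and $A_2$. By (2.2), on $\Pi$ we have
$$\iota\operatorname{Ad}(X)\iota=\operatorname{Ad}(tX),\qquad \iota\operatorname{Ad}(Y)\iota=\operatorname{Ad}(sY).$$
So $\iota$ commutes with the image of $\langle X,Y\rangle$ in the profinite group $\operatorname{Out}\Pi$. Hence $\iota\varphi\iota=\operatorname{Ad}(\kappa)\varphi$ for some $\kappa\in\Pi$. This gives $\iota(\tau)=\kappa\tau^{-1}\kappa^{-1}$, and therefore
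$$\tau\in V\cap\kappa^{-1}\iota(V)\kappa.\tag{3.2}$$

### 3.2. Chains

Fix a finite prime field $k$. For a profinite space $Z$, let $k[[Z]]$ be the dual of the space of locally constant functions $Z\to k$. Let $k[[Z]]_0$ be the subspace of elements of total mass zero. An injective continuous map of profinite spaces induces an injection of these vector spaces. For closed subsets $Z_1,Z_2\subset Z$,
$$k[[Z_1]]\cap k[[Z_2]]=k[[Z_1\cap Z_2]].$$

Let $H$ be free profinite on a finite set $\mathcal B_1\cup\mathcal B_2$. Put $\mathcal B_0=\mathcal B_1\cap\mathcal B_2$ and $H_i=\langle\mathcal B_i\rangle$. Then
$$k[[H/H_0]]\longrightarrow k[[H/H_1\sqcup H/H_2]]_0,\qquad hH_0\mapsto hH_2-hH_1,\tag{3.3}$$
is an isomorphism. Indeed, $k[[H/H_i]]=k[[H]]/J_i$, where $J_i$ is the left ideal generated by the elements $h-1$ with $h\in\mathcal B_i$. By profinite Fox calculus, the augmentation ideal is a free left module on the elements $h-1$ with $h\in\mathcal B_1\cup\mathcal B_2$. So it equals $J_1+J_2$, and $J_1\cap J_2=J_0$. This proves the assertion.

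Consider the graph with edge space $E=\Pi/S$ and vertex space $W=\Pi/A_1\sqcup\Pi/A_2$. Write $e,o_1,o_2$ for the trivial cosets. The edge $he$ has endpoints $ho_1$ and $ho_2$. Applying (3.3) to the basis $\{b,s\}\cup\{s,d\}$ shows that
$$\partial:k[[E]]\to k[[W]]_0,\qquad \partial(he)=ho_2-ho_1,$$
is an isomorphism. For vertices $p,q$, put $[p,q]=\partial^{-1}(q-p)$.

**Lemma 3.1.** *We have $V=\langle u,v\rangle$, $V\cap A_1=\langle u\rangle$ and $V\cap A_2=\langle v\rangle$. Moreover, $[o_1,wo_1]\in k[[Ve]]$ for every $w\in V$.*

*Proof.* Let $\Pi_0$ be the kernel of the homomorphism $\Pi\to\widehat{\mathbb Z}$ sending $(a,b,c,d)$ to $(-1,1,0,0)$. It contains $V$. Since $s\mapsto1$, it acts simply transitively on $E$. The projection $\Pi_0\to V\backslash\Pi_0$ has a continuous section [RZ, §2.2]. Hence there is a continuous $V$-equivariant map $r:E\to V$ with $r(e)=1$.

Put $W_V=V/\langle u\rangle\sqcup V/\langle v\rangle$ and $M=k[[W_V]]_0$. Since $u$ is conjugate in $V$ to $\varphi(c)$, the isomorphism (3.3) shows that $M$ is a free $k[[V]]$-module of rank one.

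Let $j:W_V\to W$ be the $V$-map sending the trivial cosets to $o_1$ and $o_2$. It exists by (3.1). Define module maps
$$\delta:k[[V]]\to M,\quad \delta(1)=\langle v\rangle-\langle u\rangle,\qquad\qquad \epsilon=r\,\partial^{-1}j:M\to k[[V]].$$
Then $\partial^{-1}j\delta(1)=e$, so $\epsilon\delta=\mathrm{id}$. A one-sided inverse in a profinite ring is two-sided, because this holds in finite rings. Therefore $\delta$ and $\epsilon$ are isomorphisms.

Since $\epsilon$ is injective, so is $j:W_V\to W$. This gives the two intersections. Since $\delta$ is onto, $\partial^{-1}j(M)=k[[Ve]]$. This gives the last assertion. Finally, the natural map $W_V\to V/\langle u,v\rangle$ kills $\delta(1)$, hence all of $M$. So $V/\langle u,v\rangle$ is a point. ∎

Applying $\varphi^{-1}$ to $V=\langle u,v\rangle$, we find that
$$x\text{ and }y^{f(x,y)}\text{ generate }F.\tag{3.4}$$

**Lemma 3.2.** *The sets $E_1=Ve$ and $E_2=\kappa^{-1}\iota(V)e$ share two distinct edges with the same endpoint in $\Pi/A_1$.*

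*Proof.* Both sets are stable under $T=\langle\tau\rangle$, by (3.2). For all vertices $p,q$,
$$[p,\tau p]-[q,\tau q]=(1-\tau)[p,q].$$
So the image $\omega$ of $[p,\tau p]$ in $k[[T\backslash E]]$ does not depend on $p$.

For $p=o_1$, Lemma 3.1 gives $[p,\tau p]\in k[[E_1]]$. The involution $\iota$ acts on the graph, fixing $e$ and exchanging $o_1$ and $o_2$. Hence for $p=\kappa^{-1}o_2$, the same lemma and (3.2) give $[p,\tau p]\in k[[E_2]]$. Therefore
$$\omega\in k[[T\backslash(E_1\cap E_2)]].$$

The endpoint map $E\to\Pi/A_1$ sends $[o_1,\tau o_1]$ to $o_1-\tau o_1$. So the induced map on $T$-orbits kills $\omega$. If the lemma were false, the endpoint map would be injective on $E_1\cap E_2$. The induced map would then be injective on $T\backslash(E_1\cap E_2)$, forcing $\omega=0$.

It remains to show that $\omega\ne0$. Let $\chi_1,\chi_2:\Pi\to k$ send $(a,b,c,d)$ to $(1,0,0,-1)$ and $(0,1,-1,0)$, respectively. Then $\chi_i(A_i)=0$ and $\chi_i(\tau)=\chi_i(t)=1$. Define a locally constant function $\eta$ on $W$ by $\eta(ho_i)=\chi_i(h)$. The function $\eta\circ\partial$ on $E$ is $T$-invariant. Its value on $\omega$ is $\eta(\tau o_1)-\eta(o_1)=1$. ∎

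### 3.3. The hexagon

By Lemma 3.1 and its image under $\iota$, the two edges in Lemma 3.2 have the form
$$we=\kappa^{-1}w'e,\qquad wu^\lambda e=\kappa^{-1}w'\iota(v)^\mu e,$$
with $w\in V$, $w'\in\iota(V)$, $\lambda,\mu\in\widehat{\mathbb Z}$ and $\lambda\neq0$. The first equality gives $\kappa^{-1}w'=ws^m$ for some $m\in\widehat{\mathbb Z}$. The second then gives
$$u^\lambda=s^m\iota(v)^\mu s^n$$
for some $n\in\widehat{\mathbb Z}$.

This is an equation in $A_1$. Identify $A_1$ with $F$ by $(b,c,s^{-1})=(x,y,z)$. Then $u=y^{f(z,y)}$ and $\iota(v)=x^{f(z,x)}$. Abelianizing gives $m+n=\lambda=-\mu$. Thus
$$(x^\lambda)^{f(z,x)}\;z^m\;(y^\lambda)^{f(z,y)}\;z^n=1,\qquad m+n=\lambda\ne0.\tag{3.5}$$

*The element $\lambda$ is a unit.* Suppose that $\lambda\in\ell\widehat{\mathbb Z}$ for a prime $\ell$. Let $\zeta$ be a primitive $\ell$-th root of unity. For $N\ge1$, let $x$ and $y$ act on $\mathbb Z[\zeta]/N$ by $\xi\mapsto\zeta\xi+1$ and $\xi\mapsto\zeta^{-1}\xi$. Then $x^\ell$ and $y^\ell$ act trivially, while $z$ acts with order $N$. Equation (3.5) gives $N\mid\lambda$ for all $N$, a contradiction.

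*We have $\lambda=2m+1$.* Send $x,y$ to $1+E_{12}$ and $1+E_{23}$ in the Heisenberg group over $\widehat{\mathbb Z}$. All values of $f$ are central there, so (3.5) becomes $x^\lambda z^my^\lambda=z^{-n}$. The corner entries give
$$\tfrac12m(m-1)+\lambda(n-m)=\tfrac12n(n+1).$$
Since $m+n=\lambda$, this says $\lambda(n-m-1)=0$. Hence $n=m+1$.

*Equation* (II) *holds.* For a basis $(p,q)$ of $F$, define
$$\alpha_{p,q}:\quad p\mapsto p^\lambda,\qquad q\mapsto(q^\lambda)^{f(p,q)}.$$
By (3.4) this endomorphism is onto, hence an automorphism. Equation (I) gives
$$\alpha_{q,p}=\operatorname{Ad}(f(p,q))\,\alpha_{p,q}.$$
Since $y=x^{-1}z^{-1}$, equation (3.5) gives $\alpha_{z,x}(y)=z^m(y^\lambda)^{f(z,y)}z^{-m}$. This proves the first of the identities
$$\alpha_{z,x}=\operatorname{Ad}(z^m)\alpha_{z,y},\qquad \alpha_{x,y}=\operatorname{Ad}(x^m)\alpha_{x,z},\qquad \alpha_{y,z}=\operatorname{Ad}(y^m)\alpha_{y,x}.$$
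The other two follow by conjugating with the automorphism $x\mapsto y\mapsto z\mapsto x$.

Pass successively through $\alpha_{x,y},\alpha_{x,z},\alpha_{z,x},\alpha_{z,y},\alpha_{y,z},\alpha_{y,x}$ and back to $\alpha_{x,y}$. We obtain
$$\alpha_{x,y}=\operatorname{Ad}\big(x^mf(z,x)z^mf(y,z)y^mf(x,y)\big)\,\alpha_{x,y}.$$
Since $F$ has trivial centre, (II) follows. Thus $(\lambda,f)\in\widehat{GT}$.

*Uniqueness.* Composing with $(-1,1)$ shows that $(-\lambda,f)\in\widehat{GT}$. Conversely, suppose that $(\lambda',f)\in\widehat{GT}$. Then $(\lambda,f)^{-1}(\lambda',f)=(\lambda'/\lambda,1)$. Write $\lambda'/\lambda=2i+1$. Equation (II) gives $(xy)^i=y^ix^i$.

Let $\zeta$ be a root of unity of order $N\ge3$. Send $x,y$ to the affine maps $\xi\mapsto\zeta\xi+1$ and $\xi\mapsto\zeta\xi$ of $\mathbb Z[\zeta]\otimes\widehat{\mathbb Z}$. The images of $x,y,xy$ have order dividing $N$. Comparing translation parts therefore gives the equality
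$$\frac{\zeta^{2i}-1}{\zeta^2-1}=\zeta^i\,\frac{\zeta^i-1}{\zeta-1}$$
in $\mathbb Z[\zeta]$. It is equivalent to $(\zeta^i-1)(\zeta^{i+1}-1)=0$. So $i\equiv0$ or $-1$ modulo every $N\geq 3$, and $i\in\{0,-1\}$. This proves Theorem A. ∎

*Remark.* The existence proof also works for pro-$\ell$ completions, with $k=\mathbb F_\ell$ and $N$ a power of $\ell$. So the quadratic extension allowed in Furusho's pro-$\ell$ theorem is never needed.

## 4. Proof of Theorem B

Let $(\lambda,f)\in\widehat{GT}$. Consider $\widehat{\mathbb Z}\wr\mathbb Z/2=\langle u,u'\rangle\rtimes\langle\varepsilon\rangle$, where $u'=\varepsilon u\varepsilon$. Its commutator subgroup is generated by $uu'^{-1}$. So there is a unique $\rho\in\widehat{\mathbb Z}$ with
$$f(\varepsilon,u)=u^\rho\,(\varepsilon u\varepsilon)^{-\rho}.\tag{4.1}$$
This identity then holds in any profinite group in which $\varepsilon^2=1$ and $u$ commutes with $\varepsilon u\varepsilon$.

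The next two lemmas are identities of the "harmonic" type found for Galois elements by Nakamura and Tsunogai [NT]. We derive them from the defining equations of $\widehat{GT}$.

**Lemma 4.1.** *If $(pq)^2=1$ in a profinite group, then*
$$f(p^2,q)=q^{-2\rho}f(p,q)\,p^{-2\rho},\qquad f(p,q^2)=q^{2\rho}f(p,q)\,p^{2\rho}.\tag{4.2}$$
*If $(pq)^2$ merely commutes with $p$ and $q$, then*
$$f(p,q^2)=q^{4\rho}f(p^2,q)\,p^{4\rho}\,(pq)^{-4\rho}.\tag{4.3}$$

*Proof.* Suppose that $(pq)^2=1$. In $\langle p,q\rangle\wr\mathbb Z/2$, with $\varepsilon$ exchanging the factors, take
$$(y_1,\dots,y_5)=\big(\varepsilon,\ (p^2,1),\ (q,q),\ (p,p),\ (1,q^2)\big).$$
Each $y_i$ commutes with $y_{i+2}$. The element $w=p^{-1}q^{-1}$ satisfies $w^2=1$, and
$$y_1y_4^{-1}y_3^{-1}=\varepsilon\,(w,w),\qquad y_5y_2^{-1}y_3^{-1}=(wqw,\,q).$$
These two elements commute. So Lemma 2.1 and (4.1) give
$$\big(f(p^2,q),1\big)\big(1,f(p,q^2)\big)\big(p^{2\rho},p^{-2\rho}\big)=\big(q^{-2\rho},q^{2\rho}\big)\big(f(p,q),f(p,q)\big).$$
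The two coordinates are (4.2).

For (4.3), work in the universal profinite group on $p,q$ in which $(pq)^2$ is central. By (4.2), the two sides of (4.3) differ by a power of $(pq)^2$. They agree in the abelianization $\widehat{\mathbb Z}^2$, so that power is trivial. ∎

**Lemma 4.2.** *We have $\rho=\rho_2$. If $u,\varepsilon$ lie in a profinite group and $\varepsilon^2=1$, then*
$$g(u,\varepsilon u\varepsilon)=f(u,\varepsilon)\,u^{2\rho}.\tag{4.4}$$

*Proof.* In $\Gamma$, put $p=\sigma_1\sigma_2\sigma_1^{-1}=\theta x^{-1}$. Then $x\theta p=1$ and $p^2=z$. The automorphism (2.6) satisfies
$$\alpha(p)=x^m(p^\lambda)^{f(x,z)}x^{-m}.$$
Applying $\alpha$ to $x\theta p=1$ and to $xyz=1$ gives
$$x^\lambda\cdot f^{-1}\theta\cdot x^m(p^\lambda)^{f(x,p^2)}x^{-m}=1,\tag{4.5}$$
$$x^\lambda\cdot (y^\lambda)^{f(x,y)}\cdot x^m(z^\lambda)^{f(x,z)}x^{-m}=1.$$
The second is an identity in the free group $F$, so we may substitute $(x,\theta,p)$ for $(x,y,z)$. As $\lambda$ is odd, the result is
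$$x^\lambda\cdot\theta^{f(x,\theta)}\cdot x^m(p^\lambda)^{f(x,p)}x^{-m}=1.\tag{4.6}$$

Since $(px)^2=1$, equations (4.2) and (I) give $f(x,p^2)=p^{2\rho}f(x,p)x^{2\rho}$. Conjugate (4.6) by $x^{2\rho}$ and compare with (4.5). We obtain
$$f^{-1}\theta=\theta^{g_0},\qquad\text{where } g_0=f(x,\theta)x^{2\rho}.$$

Now $\langle x,\theta\rangle=F\rtimes\langle\theta\rangle$, so $g_0\in F$. The last equation says that $f=g_0(y,x)^{-1}g_0(x,y)$. Thus $g=g_0$. By (4.1) and (I), $f(x,\theta)\equiv x^{-\rho}y^\rho\bmod F'$. Hence $g\equiv(xy)^\rho$, and $\rho=\rho_2$. Finally, apply the homomorphism on $F\rtimes\langle\theta\rangle$ sending $(x,y,\theta)$ to $(u,\varepsilon u\varepsilon,\varepsilon)$ to get (4.4). ∎

**Relation (IV).** Apply (4.3) with $p=\sigma_1$ and $q=\sigma_2^2$. Here $(pq)^2=(\sigma_1\sigma_2)^3$ is central in $\widehat B_3$, and the result is (IV).

**Relation (III′).** We prove it in $\widehat B_4$ modulo the full twist, which maps to the mapping class group in question. Put $P=\sigma_1\sigma_3$. The half twist $\Delta=(P\sigma_2)^2=(\sigma_2P)^2$ satisfies
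$$\Delta^2=1,\qquad\Delta\sigma_i\Delta=\sigma_{4-i},\qquad\Delta x_{45}\Delta=x_{51}.$$
Take
$$(y_1,\dots,y_5)=(\Delta,\ x_{45},\ P^2,\ \sigma_2,\ \sigma_1^4).$$
The element $\Delta$ commutes with $P$ and $\sigma_2$, and $x_{45}$ commutes with $\sigma_1$ and $\sigma_2$. Hence each $y_i$ commutes with $y_{i+2}$.

For the last hypothesis of Lemma 2.1, put $\eta=\sigma_2\sigma_1^2\sigma_2=x_{45}\sigma_1^{-2}$. It commutes with $\sigma_1$, and $\sigma_3\eta\sigma_3=x_{14}x_{24}x_{34}=x_{45}^{-1}$. Therefore
$$y_1y_4^{-1}y_3^{-1}=P\sigma_2P^{-1},\qquad y_5y_2^{-1}y_3^{-1}=(\sigma_3^2\eta)^{-1}=Px_{45}P^{-1}.$$
These commute, so
$$f(x_{45},P^2)\,f(\sigma_2,\sigma_1^4)\,f(\Delta,x_{45})=f(\Delta,\sigma_1^4)\,f(\sigma_2,P^2).$$
Write $G=g(x_{45},x_{51})$. The five terms are
$$\begin{aligned}
f(x_{45},P^2)&=f(x_{45},x_{34})&&\text{by (2.1)},\\
f(\sigma_2,\sigma_1^4)&=\sigma_1^{8\rho}f(x_{23},x_{12})\,\sigma_2^{4\rho}x_{45}^{-2\rho}&&\text{by (4.3)},\\
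f(\Delta,x_{45})&=x_{45}^{2\rho}\,G^{-1}&&\text{by (4.4) and (I)},\\
f(\Delta,\sigma_1^4)&=\sigma_1^{4\rho}\sigma_3^{-4\rho}&&\text{by (4.1)},\\
f(\sigma_2,P^2)&=P^{4\rho}f(\sigma_2^2,P)\,\sigma_2^{4\rho}&&\text{by (4.3) and }\Delta^2=1.
\end{aligned}$$
Now $\sigma_1$ commutes with $f(x_{45},x_{34})$, and $\sigma_2$ commutes with $G$. Cancelling $\sigma_1^{8\rho}$ on the left and $\sigma_2^{4\rho}$ on the right leaves
$$f(x_{45},x_{34})\,f(x_{23},x_{12})\,G^{-1}=f(\sigma_2^2,P).$$
Inverting and using (I) gives (III′). This proves Theorem B. ∎

## 5. The group without the pentagon

### 5.1. A lifting theorem

Let $\Phi=\langle\gamma_1,\dots,\gamma_r\mid\gamma_1\cdots\gamma_r=1\rangle$, a free profinite group of rank $r-1$.

**Theorem 5.1.** *Let $R$ be a closed normal subgroup of $\Phi$, let $\lambda\in\widehat{\mathbb Z}^\times$, and let $h_1,\dots,h_r\in\Phi$. Put $\gamma_i'=h_i\gamma_i^\lambda h_i^{-1}$. The following are equivalent.*

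1. *There are $k_i\in h_iR$ such that $\gamma_i\mapsto k_i\gamma_i^\lambda k_i^{-1}$ defines an automorphism of $\Phi$.*
2. *The $\gamma_i'$ generate $\Phi/R$, and $\gamma_1'\cdots\gamma_r'\in[R,\Phi]$.*

The last condition is a form of the Fried–Serre lifting invariant, and the theorem says that there is no further obstruction. The proof uses a relative Frobenius formula, in the spirit of Turaev [Tu], and an induction over subgroups as in Gaschütz's lemma.

*Proof.* Modulo $[R,\Phi]$, the element $\gamma_i'$ depends only on $h_iR$. So (1) implies (2).

Assume (2). Let $U$ be an open normal subgroup of $\Phi$. Put $D=\Phi/U$, $N=RU/U$ and $G=D/N$. It suffices to find $k_i\in h_iR$ such that the elements $k_i\gamma_i^\lambda k_i^{-1}$ generate $D$ and have product $1$ in $D$. Compactness then gives one choice that works for all $U$. That choice defines a surjective endomorphism of $\Phi$, hence an automorphism.

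Let $g_i,g_i',\bar h_i$ be the images of $\gamma_i,\gamma_i',h_i$ in $G$. Both $(g_i)$ and $(g_i')$ generate $G$ and have product $1$.

Let $\tilde G\to G$ be a finite central extension. Choose lifts $\tilde g_i$ of $g_i$ with product $1$, and any lifts $\tilde h_i$ of $\bar h_i$. The homomorphism $\gamma_i\mapsto\tilde g_i$ kills $[R,\Phi]$. Therefore
$$\prod_i\tilde h_i\tilde g_i^{\lambda}\tilde h_i^{-1}=1.\tag{5.1}$$

**Claim.** *Let $H\to G$ be a surjection of finite groups with kernel $K$. Let $e_i,\hat h_i\in H$ lift $g_i,\bar h_i$, and put $e_i'=\hat h_ie_i^\lambda\hat h_i^{-1}$. Then the product of the $K$-conjugacy classes of the $e_i$ contains as many tuples with product $1$ as the product of the $K$-conjugacy classes of the $e_i'$.*

The classes of $e_i$ and $e_i'$ have the same size. So it suffices to show that $\nu=\nu'$, where $\nu$ counts the tuples $(n_i)\in K^r$ with $\prod n_ie_in_i^{-1}=1$, and $\nu'$ is defined in the same way for the $e_i'$. Put $s_i=\sum_{n\in K}ne_in^{-1}\in\mathbb C[H]$. Then $s_1\cdots s_r\in\mathbb C[K]$, and
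$$\nu=\sum_{\psi\in\operatorname{Irr}K}\nu_\psi,\qquad \nu_\psi=\frac{\psi(1)}{|K|}\,\psi(s_1\cdots s_r).$$
Define $\nu'_\psi$ similarly.

Let $\pi_\psi\in\mathbb C[K]$ be the central idempotent of $\psi$. Each $s_i$ commutes with $\mathbb C[K]$, and also satisfies $s_i\pi_\psi=\pi_{g_i\psi}s_i$. So $\pi_\psi s_i=0$ unless $g_i$ fixes $\psi$. Hence $\nu_\psi=0$ unless $\psi$ is $G$-invariant. The same holds for $\nu'_\psi$.

Suppose that $\psi$ is $G$-invariant. Its representation extends to a projective representation of $H$ whose cocycle is inflated from $G$ and takes values in roots of unity [Is, Chapter 11]. So for some finite central extension $\tilde G$ of $G$, it extends from $K\times1$ to a representation of $H\times_G\tilde G$. Call the character $\tilde\psi$.

Choose $\tilde g_i$ with product $1$ and put $\tilde e_i=(e_i,\tilde g_i)$. By Schur's lemma, $\sum_{n\in K}n\tilde e_in^{-1}$ acts as the scalar $|K|\tilde\psi(\tilde e_i)/\psi(1)$. The product of these $r$ sums is $s_1\cdots s_r$, viewed in $\mathbb C[K\times 1]$. By (5.1), the same argument applies to the elements $(e_i',\tilde h_i\tilde g_i^\lambda\tilde h_i^{-1})$, which are conjugate to $\tilde e_i^\lambda$. Thus
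$$\nu_\psi=\Big(\frac{|K|}{\psi(1)}\Big)^{r-1}\prod_i\tilde\psi(\tilde e_i),\qquad \nu'_\psi=\Big(\frac{|K|}{\psi(1)}\Big)^{r-1}\prod_i\tilde\psi(\tilde e_i^{\lambda}).$$
So $\nu'$ is the image of $\nu$ under the automorphism $\zeta\mapsto\zeta^\lambda$ of the field generated by all roots of unity. Since $\nu$ is an integer, $\nu'=\nu$. This proves the claim.

Let $C_i,C_i'\subset D$ be the $N$-conjugacy classes of the images of $\gamma_i,\gamma_i'$. Let $H\le D$ map onto $G$, and choose lifts $\hat h_i\in H$. The map $e\mapsto\hat h_ie^\lambda\hat h_i^{-1}$ is a bijection $C_i\cap H\to C_i'\cap H$ that respects $(H\cap N)$-conjugacy. By the claim, $\prod(C_i\cap H)$ and $\prod(C_i'\cap H)$ contain equally many tuples with product $1$.

Every such tuple generates a subgroup mapping onto $G$. By induction on $|H|$, the numbers of such tuples that generate exactly $H$ also agree. For $H=D$, the first number is positive, as the image of $(\gamma_i)$ shows. Hence so is the second, which gives the required $k_i$. ∎

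### 5.2. The finite-level images of $\widehat{GT}_0$

Take $r=3$, and map $\Phi$ onto $\Gamma$ by $(\gamma_1,\gamma_2,\gamma_3)\mapsto(\theta,\beta,\sigma_1)$. The kernel $R_0$ is normally generated by $\gamma_1^2$ and $\gamma_2^3$. These two elements are independent in $\Phi^{\rm ab}$, so $R_0\cap\Phi'=[R_0,\Phi]$.

Let $M$ be a closed normal subgroup of $\Gamma$, with preimage $R$ in $\Phi$. For $\lambda\in\widehat{\mathbb Z}^\times$, call $\theta'\in\Gamma/M$ *$\lambda$-admissible* if

* $\theta'$ and $\sigma_1$ generate $\Gamma/M$, and
* there are $h_1,h_2\in\Phi$ such that $h_1\gamma_1h_1^{-1}$ maps to $\theta'$ and
$$h_1\gamma_1^\lambda h_1^{-1}\cdot h_2\gamma_2^\lambda h_2^{-1}\cdot\gamma_3^\lambda\in[R,\Phi].\tag{5.2}$$

**Corollary 5.2.** *An element $\theta'$ is $\lambda$-admissible if and only if some $\alpha\in\operatorname{Aut}\Gamma$ satisfies $\alpha(\sigma_1)=\sigma_1^\lambda$ and $\alpha(\theta)M=\theta'$.*

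*Proof.* Suppose that $\theta'$ is admissible. Apply Theorem 5.1 with $h_3=1$, and compose with $\operatorname{Ad}(k_3^{-1})$. The resulting automorphism preserves $R_0$ and descends to the required $\alpha$.

Conversely, every element of finite order in $\Gamma$ is conjugate into a free factor [HR]. Also, $\alpha$ acts as the $\lambda$-th power on $\Gamma^{\rm ab}=\mathbb Z/6$. So $\alpha(\theta)$ and $\alpha(\beta)$ are conjugates of $\theta^\lambda$ and $\beta^\lambda$. Lift the conjugating elements to $h_1,h_2\in\Phi$. The product in (5.2) then lies in $R_0\cap\Phi'\subset[R,\Phi]$. Generation is clear. ∎

Let $M\subset F$ be open and normal in $\Gamma$, and let $n$ be the order of $x$ modulo $M$. Replacing $M$ by $M\cap F'F^n$ leaves $n$ unchanged. So the subgroups with $M\subset F'F^n$ are cofinal.

**Theorem 5.3.** *Assume that $M\subset F'F^n$, and let $(\lambda,f)\in\widehat{\mathbb Z}^\times\times F'$. There is $f_1\in fM$ with $(\lambda,f_1)\in\widehat{GT}_0$ if and only if $f^{-1}\theta M$ is $\lambda$-admissible.*

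*Proof.* Necessity follows from (2.6) and Corollary 5.2.

Conversely, Corollary 5.2 gives $\alpha$ with $\alpha(\theta)=f_0^{-1}\theta$ and $f_0\in fM$. Since $\alpha(\theta)^2=1$, we have $f_0\equiv x^jy^{-j}\bmod F'$ for some $j$. Since $f_0\in F'F^n$, we have $n\mid j$. Then $\operatorname{Ad}(x^j)\alpha$ has the form (2.6), with $f_1=y^jf_0x^{-j}\in F'\cap fM$. ∎

This is a finite criterion. Put $G=\Gamma/M$. When the product in (5.2) lies in $R$, it defines an element of the finite group
$$(R\cap\Phi')/[R,\Phi]=H_2(G,\mathbb Z).$$
That element depends only on the images of $h_1,h_2$ in $G$ and on $\lambda$ modulo $|G|^2$.

### 5.3. Proof of Theorem C

We use the representation
$$\sigma_1\mapsto\begin{pmatrix}1&-1\\0&1\end{pmatrix},\qquad\sigma_2\mapsto\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
Write $F''$ for the second derived subgroup of $F$.

**Lemma 5.4.** *If $f\in F''$ satisfies* (III), *then the matrix $f(\sigma_1^2,\sigma_2^2)\in SL_2(\widehat{\mathbb Z})$ has lower left entry $0$.*

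*Proof.* By (2.4), $f(X,Y)\equiv f(X,Ys)\bmod\Pi''$. So conjugation by $f(X,Y)$ fixes $c$ and $d$ modulo $\Pi''$. It therefore fixes $t=(cd)^{-1}$ modulo $\Pi''$.

The quotient of $\Pi$ by the relations $a^2=b^2=c^2=d^2=1$ is the metabelian group $\widehat{\mathbb Z}^2\rtimes\{\pm1\}$. Its translation subgroup has basis $t,s$. By (2.2), $X$ acts there by $(t,s)\mapsto(t,t^{-2}s)$, and $Y$ by $(t,s)\mapsto(ts^2,s)$. These are the matrices of $\sigma_1^2$ and $\sigma_2^2$. Thus $f(\sigma_1^2,\sigma_2^2)$ fixes the first basis vector. ∎

Let $\Sigma$ be the maximal prosolvable quotient of $\Gamma$, and let $L=\prod_{p\ge5}PSL_2(\mathbb F_p)$. The map $\Gamma\to\Sigma\times L$ is onto, because the factors of $L$ are pairwise non-isomorphic nonabelian simple groups. Let $M$ be its kernel, and $R$ the preimage of $M$ in $\Phi$.

For $J\in\widehat{\mathbb Z}$, choose $h\in\Phi$ mapping to $(1,\sigma_1^J)\in\Sigma\times L$. In the central extension $\Phi/[R,\Phi]$ of $\Sigma\times L$, the preimages of $\Sigma$ and $L$ commute. Indeed, their commutator pairing is bimultiplicative, and $L$ is topologically perfect.

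In this extension, write $\gamma_3=\gamma_\Sigma\gamma_L$ with factors in the two preimages. Then $h$ equals $\gamma_L^J$ times a central element, so it commutes with $\gamma_3$. Hence
$$h\gamma_1h^{-1}\cdot h\gamma_2h^{-1}\cdot\gamma_3=h\gamma_3^{-1}h^{-1}\gamma_3\in[R,\Phi].$$
The images of $h\gamma_1h^{-1}$ and $\gamma_3$ generate $\Sigma\times L$, since they are simultaneously conjugate to $\theta$ and $\sigma_1$.

Corollary 5.2 now gives an automorphism $\alpha_J$ of $\Gamma$ that fixes $\sigma_1$ and induces $\operatorname{Ad}(1,\sigma_1^J)$ on $\Sigma\times L$.

Let $\alpha$ be any automorphism with these two properties, and put $f=\theta\,\alpha(\theta)^{-1}$. Then $f$ is trivial in $\Sigma$, so $f\in F''$. Thus $\alpha\in\widehat{GT}_0$ by (2.6). The image of $f$ in $PSL_2(\mathbb F_p)$ is
$$\sigma_2^J\sigma_1^{-J}=\pm\begin{pmatrix}1&J\\J&1+J^2\end{pmatrix}.$$
By Lemma 5.4, $\alpha\in\widehat{GT}$ forces $J\equiv0\bmod p$ for all $p\ge5$.

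Apply this to $\alpha_J^{-1}\alpha_{J'}$, which has the two properties for $J'-J$. The cosets $\alpha_J\widehat{GT}$ and $\alpha_{J'}\widehat{GT}$ are distinct whenever $J$ and $J'$ have distinct images in $\prod_{p\ge5}\mathbb F_p$. So there are at least $2^{\aleph_0}$ cosets, and there are no more because $\widehat{\mathbb Z}^\times\times F$ has that cardinality. ∎

## 6. Consequences for GT-shadows

We use the terminology of [DLL]. Let $\mathsf N\le PB_4$ be a normal subgroup of $B_4$ of finite index. A GT-shadow $[(m,f)]$ for $\mathsf N$ is a solution of the hexagons and the pentagon modulo $\mathsf N$ whose induced maps on pure braid groups are onto. It is *charming* if $f$ can be chosen in $[F_2,F_2]$ and the induced map on the discrete free group $F_2=\langle x,y\rangle$ is onto its finite quotient. It is *genuine* if it comes from $\widehat{GT}$, and *fake* otherwise.

Although the Furusho property fails in many finite quotients, it always holds after passing to a deeper one.

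**Corollary 6.1.** *For every $\mathsf N$ there is $\mathsf K\le\mathsf N$, normal and of finite index in $B_4$, with the following property. If $f\in F_2$ satisfies the pentagon modulo $\mathsf K$, then $[(m,f)]$ is a genuine shadow for $\mathsf N$ for some $m$.*

*Proof.* The solution sets in $F$ of the pentagon modulo $\mathsf K$ form a filtered family of compact sets. By Theorem A, their intersection lies in the open set of those $f$ that agree at level $\mathsf N$ with the second coordinate of an element of $\widehat{GT}$. So one member of the family lies in that open set. ∎

Question 4.6 of [DLL] asks whether a charming shadow can be fake. It can. For a group $G$, let $\mathsf V(G)$ be the verbal subgroup $G^9\,[G,G]^3\,[G,[G,G]]$.

**Proposition 6.2.** *For $\mathsf N=\mathsf V(PB_4)$, the pair $(m,f)=(0,\,xyx^{-1}y^{-1})$ is a fake charming GT-shadow.*

*Proof.* Verbal subgroups are preserved by homomorphisms, and $PB_3$ is a retract of $PB_4$. Hence, in the notation of [DLL], $\mathsf N_{PB_3}=\mathsf V(PB_3)$ and $N_{\rm ord}=9$.

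Modulo $\mathsf N$, commutators are central and bimultiplicative. The two sides of (III) therefore differ by $[x_{12},x_{34}][x_{13},x_{24}]$. This is trivial modulo triple commutators, so the pentagon holds.

For $m=0$, the hexagons of [DLL] read
$$\sigma_1f^{-1}\sigma_2f=f^{-1}\sigma_1\sigma_2,\qquad f^{-1}\sigma_2f\sigma_1=\sigma_2\sigma_1f.$$
Modulo $\mathsf V(PB_3)$, conjugation by either $\sigma_i$ inverts $f$. So both equations reduce to $f^3=1$, which holds.

Since $f$ is central in $PB_3/\mathsf V(PB_3)$, the induced maps on $PB_2$, $PB_3$ and $F_2$ are the quotient maps [DLL, Corollary 2.8]. By [DLL, Proposition 2.10] the pair is a shadow, and it is charming.

Suppose that it comes from $(2\hat m+1,\hat f)\in\widehat{GT}$. In the Heisenberg group of §3.3, $\hat f$ maps to a central element with corner entry $c_2$, say. Then $9\mid\hat m$ and $c_2\equiv1\bmod3$. But (II) gives $6c_2=\hat m(\hat m+1)$ in that group. Hence $3\mid c_2$, a contradiction. ∎
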